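\documentclass[reqno,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\newcommand\Z{{\mathbb Z}}
\newcommand\R{{\mathbb R}}
\newcommand\E{{\mathbb E}}
\newcommand\PP{{\mathbb P}}
\newcommand\ii{{\mathrm i}}
\newcommand\K{{\mathcal K}}
\newcommand\Cov{\operatorname{Cov}}
\newcommand\re{\operatorname{Re}}
\newcommand\wick[1]{{:}#1{:}}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\title{Sharp superdiffusivity of the asymmetric energy model in dimension one and two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Interacting diffusions, superdiffusivity, KPZ class.}

\begin{document}

\begin{abstract}
We determine the growth of the diffusion coefficient of the asymmetric energy model (AEM) of Giardin\`a, Kurchan and Redig, a non-attractive system with unbounded energies. It is of exact order $t^{1/3}$ in dimension one and $(\log t)^{2/3}$ in dimension two, as predicted for the KPZ class. In dimension two we compute the prefactor when the asymmetry is parallel to an axis. The estimates hold at every large time, for every temperature and every non-zero asymmetry.
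\end{abstract}

\maketitle

\section{Introduction}

The slope of an interface governed by the equation of Kardar, Parisi and Zhang \cite{KPZ} and the density of a driven diffusive system are believed to have the same fluctuations on large scales. These fluctuations can be measured by the bulk diffusion coefficient $D(t)$, the second moment of the density correlation function divided by time. The mode coupling analysis of van Beijeren, Kutner and Spohn \cite{BKS} predicts that $D(t)$ grows like $t^{1/3}$ for $d=1$ and like $(\log t)^{2/3}$ for $d=2$, and stays bounded for $d\ge3$.

In dimension one the exponent $1/3$ has been established for the nearest neighbour asymmetric simple exclusion process (ASEP) \cite{BS} and for the KPZ equation \cite{BQS}. KPZ exponents are also known for Hammersley's process \cite{CG} and for a class of attractive interacting diffusions \cite{LNS}. These proofs rely on monotonicity. The exponent has been transferred to finite range exclusion \cite{QV1} and to a quantum exclusion process \cite{RS}, whose resolvents can be compared with that of ASEP. The resolvent method of Landim, Quastel, Salmhofer and Yau \cite{LQSY} does not need monotonicity, but for general lattice gases it places $D(t)$ only between $t^{1/4}$ and $t^{1/2}$ \cite{QV2}.

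In dimension two, Yau \cite{Y} obtained the $(\log t)^{2/3}$ law for ASEP up to diverging corrections. Exact asymptotics were proved by Cannizzaro, Moulard and Toninelli \cite{CMT} for the stochastic Burgers equation (see also \cite{CKM}), and by Moulard \cite{M} for ASEP with uniaxial asymmetry. These works use the chaos expansion of a Gaussian or a Bernoulli conserved field.

None of these results applies to the Asymmetric Energy Model (AEM) introduced in \cite{GKR}. It is not attractive, its noise is degenerate, and its drift is unbounded relative to its noise. Assuming that the infinite dynamics exists, Bernardin \cite{B} proved the lower bounds $t^{1/4}$ for $d=1$ and $(\log t)^{1/2}$ for $d=2$ in the sense of Laplace transforms. He observed that neither the couplings of \cite{BS} nor the expansion of \cite{Y} seem to be usable. We know of no later improvement for this model.

In this paper we prove the prediction of \cite{BKS} for AEM in both dimensions, with matching upper and lower bounds at every large time (Theorems \ref{th:1} and \ref{th:2}). In each dimension we write down an explicit approximate solution of the resolvent equation. For $d=1$ it is the expected maximum of the difference of two height functions. Its equation comes from the time reversal symmetry of the last passage problem behind Hammersley's process \cite{AD,Se}. Its gradient is controlled by a random walk in a wedge of angle $2\pi/3$. The perturbation of the density is borrowed from \cite{CG,BS}, and the idea of comparing two generators from \cite{Sh,QV1}. For $d=2$ the solution is a polynomial whose dual particles are hierarchically separated, so that at most two of them interact. Its effective diffusivity follows the flow equation of \cite{CMT}. Its multiplicative structure is inspired by the correctors of Chatzigeorgiou, Morfe, Otto and Wang \cite{CMOW} for a diffusion in a random drift.

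Section 2 describes the model and states the results. Section 3 collects what we need from duality, and Section 4 reduces the theorems to the construction of one function. This function is built in Section 5 for $d=1$ and in Section 6 for $d=2$. Section 7 contains some remarks. The infinite dynamics is constructed in the appendix.

\section{The Asymmetric Energy Model (AEM)}

Each site $x\in\Z^d$ carries a momentum $p_x\in\R$ and an energy $E_x=p_x^2$. Let $X_{x,y}=p_y\partial_{p_x}-p_x\partial_{p_y}$ and $a=(a_1,\dots,a_d)\in\R^d$. The generator is $L=S+A$, where
\[
S=\sum_{i,x}X_{x,x+e_i}^2,\qquad A=\sum_{i,x}a_i\,p_xp_{x+e_i}X_{x,x+e_i}.
\]
Let $\mu_T$ be the centred Gaussian product measure of variance $T$, with expectation $\langle\cdot\rangle$. In $L^2(\mu_T)$, $S$ is symmetric and $A$ is antisymmetric. We put $\eta_x=E_x-T$ and $q^i_x=\eta_x\eta_{x+e_i}$, and write $\tau_x$ for the shift. Then
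\begin{equation}\label{eq:cont}
L\eta_x=2\Delta\eta_x+2T\sum_ia_i(\eta_{x+e_i}-\eta_{x-e_i})+2\sum_ia_i(q^i_x-q^i_{x-e_i}).
\end{equation}
Up to a gradient, the normalized current of \cite{B} is $w_i=2a_iq^i_0$. The following statement, proved in the appendix, takes the place of the assumption made in \cite{B}.

\begin{prop}\label{prop}
As $N\to\infty$, the stationary dynamics on the discrete torus of side $N$ converges to a stationary solution of the stochastic differential equations associated with $L$ on $\Z^d$. For local polynomials $f,g$, the covariance of $\tau_xf(p(t))$ and $g(p(0))$ converges to its infinite volume value. It decays faster than any power of $|x|$, uniformly in $N$ and in bounded $t$.
\end{prop}

Let $S(x,t)=\langle\eta_x(t)\eta_0(0)\rangle$ and $v=-4Ta$. We study
\[
D_{i,i}(t)=\frac1{4T^2t}\sum_x(x_i-v_it)^2S(x,t),\qquad
\sigma(k,t)=\sum_x\big[1-\cos k\cdot(x-vt)\big]S(x,t),
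\]
and the quantity denoted by $\ll w_i,(\lambda-L)^{-1}w_i\gg$ in \cite{B}, namely
\[
R_i(\lambda)=\int_0^\infty e^{-\lambda t}\sum_x\langle\tau_xw_i(p(t))\,w_i(p(0))\rangle\,dt .
\]
We show in Section 4 that
\begin{equation}\label{eq:GK}
\lambda^2\int_0^\infty e^{-\lambda t}\,tD_{i,i}(t)\,dt=2+\frac{R_i(\lambda)}{2T^2}.
\end{equation}
The numerical constants here and the sign of $v$ differ from those printed in \cite{B}; orders of magnitude are not affected.

Constants $c,C>0$ may depend on $a$ and $T$, and $f\asymp g$ means $cg\le f\le Cg$. Throughout, $\lambda$ is small and $t$ is large.

\begin{theo}\label{th:1}
Let $d=1$ and $a\ne0$. Then
\[
R_1(\lambda)\asymp\lambda^{-1/3},\qquad D_{1,1}(t)\asymp t^{1/3},\qquad \sum_x|x-vt|\,S(x,t)\asymp t^{2/3}.
\]
Moreover $\sigma(k,t)\le Ck^2t^{4/3}$ for all $k$, and $\sigma(k,t)\ge ck^2t^{4/3}$ for $|k|\le ct^{-2/3}$.
\end{theo}

\begin{theo}\label{th:2}
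Let $d=2$ and $a_1\neq0$. Then
\[
R_1(\lambda)\asymp|\log\lambda|^{2/3},\qquad D_{1,1}(t)\asymp(\log t)^{2/3}.
\]
If in addition $a_2=0$, then
\[
R_1(\lambda)=4T^2\Big(\frac{3a_1^2T^2}{4\pi}|\log\lambda|\Big)^{2/3}+O\Big(|\log\lambda|^{1/2}(\log|\log\lambda|)^C\Big),
\qquad
\lim_{t\to\infty}\frac{D_{1,1}(t)}{(\log t)^{2/3}}=2\Big(\frac{3a_1^2T^2}{4\pi}\Big)^{2/3}.
\]
\end{theo}

Dividing $p$ by $\sqrt T$ turns $(a,T)$ into $(aT,1)$. It leaves $D$ unchanged and divides $S(x,t)$ and $R_i$ by $T^2$. So we take $T=1$ from now on.

We work on the torus, with $N$ large depending on $\lambda$, and all constants are independent of $N$. Proposition \ref{prop} and dominated convergence then give the estimates in infinite volume. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product (antilinear on the left) and the norm of $L^2(\mu_1)$, and we set
\[
\|g\|_{1,\lambda}^2=\lambda\|g\|^2+\sum_{i,x}\|X_{x,x+e_i}g\|^2,\qquad
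\|f\|_{-1,\lambda}=\sup_{g\in C_c^\infty}\frac{|\langle g,f\rangle|}{\|g\|_{1,\lambda}}.
\]

\section{Duality}

This section is used only for $d=2$. Let $h_n$ be the monic Hermite polynomials. To a configuration $\xi$ of $|\xi|=\sum_x\xi_x$ dual particles we associate
\[
H_\xi=\prod_xh_{2\xi_x}(p_x),\qquad \|H_\xi\|^2=\prod_x(2\xi_x)!\,.
\]
This is the even part of the orthogonal basis of \cite{B}, normalized differently. We write $\wick{\eta_xH_\xi}=H_{\xi+\delta_x}$ and extend this notation by linearity and iteration. On distinct sites it is the ordinary product.

Define $\mathcal Tf(x)=2\Delta f(x)-2\sum_ia_i[f(x+e_i)-f(x-e_i)]$. By \eqref{eq:cont},
\begin{equation}\label{eq:L1}
L\sum_xf(x)\eta_x=\sum_x\mathcal Tf(x)\,\eta_x-2\sum_{i,x}a_i[f(x+e_i)-f(x)]\,q^i_x .
\end{equation}
For a symmetric kernel $F$, the appendix gives the following formula, in which $y=x+e_i$:
\begin{equation}\label{eq:L2}
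\begin{split}
L\sum_{x,x'}F(x,x')\wick{\eta_x\eta_{x'}}
&=\sum_{x,x'}(\mathcal T_x+\mathcal T_{x'})F(x,x')\wick{\eta_x\eta_{x'}}\\
&\quad-4\sum_{i,x,x'}a_i[F(y,x')-F(x,x')]\wick{q^i_x\eta_{x'}}
+8\sum_{i,x}a_iF(x,y)(\eta_y-\eta_x)\\
&\quad+8\sum_{i,x}\big[(1+a_i)F(x,x)+(1-a_i)F(y,y)-2F(x,y)\big]q^i_x .
\end{split}
\end{equation}

Let $J$ be an integer with $|\log\lambda|/2\le J\le|\log\lambda|$. For a function $f$ on the torus, put $|f|_*^2=\sum_xf(x)\,[(\lambda/J-\Delta)^{-1}f](x)$. The next lemma estimates an $H_{-1}$ norm by moving a single dual particle.

\begin{lemma}\label{lem:move}
If $f=\sum_{|\xi|<J}\sum_xf_\xi(x)(2\xi_x+1)^{-1}H_{\xi+\delta_x}$, then $\|f\|^2_{-1,\lambda}\le4\sum_\xi\|H_\xi\|^2|f_\xi|_*^2$.
\end{lemma}

\begin{proof}
For a real test function $g$, set $\gamma(\xi)=\langle g,H_\xi\rangle\prod_x\xi_x!/(2\xi_x)!$ and $\varpi(\xi)=\prod_x\binom{2\xi_x}{\xi_x}$. Then $\|g\|^2\ge\sum_\xi\varpi(\xi)\gamma(\xi)^2$. The operator $X_{x,y}$ maps $h_r(p_x)h_s(p_y)$ to $rh_{r-1}(p_x)h_{s+1}(p_y)-sh_{r+1}(p_x)h_{s-1}(p_y)$. Hence
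\[
\|X_{x,y}g\|^2\ge4\sum_\xi\varpi(\xi)(2\xi_x+1)(2\xi_y+1)[\gamma(\xi+\delta_x)-\gamma(\xi+\delta_y)]^2 .
\]
Put $\gamma_\xi(x)=\gamma(\xi+\delta_x)$. Since $\varpi(\xi)\le\varpi(\xi+\delta_x)$, we obtain
\[
\sum_{|\xi|<J}\varpi(\xi)\sum_x\gamma_\xi(x)\,[(\lambda/J-\Delta)\gamma_\xi](x)\le\|g\|^2_{1,\lambda}.
\]
Finally $\langle g,f\rangle=2\sum_\xi\|H_\xi\|\varpi(\xi)^{1/2}\sum_xf_\xi(x)\gamma_\xi(x)$, and the Cauchy--Schwarz inequality gives the result.
\end{proof}

For $d=2$ and $N$ large, the Fourier transform gives
\begin{equation}\label{eq:star1}
|f|_*^2\le CJ\|f\|_{\ell^1}^2,\qquad |f(\cdot+e_i)-f|_*\le\|f\|_{\ell^2}.
\end{equation}
If $\|f\|_{\ell^1}\le1$, $\|f\|_\infty\le r^{-2}$, and $f$ is supported in a ball of radius $R\ge r\ge1$, it also gives
\begin{equation}\label{eq:star2}
|f|_*^2\le C\min\Big\{\log\frac{2R}r+J\Big|\sum_xf(x)\Big|^2,\ 1+\log^+\frac J{\lambda r^2}\Big\}.
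\end{equation}
Indeed, the frequencies $|k|\ge1/r$ contribute at most $Cr^2\|f\|_{\ell^2}^2\le C$. For the others we use $|\hat f(k)|\le\min(1,|\sum f|+R|k|)$.

\begin{cor}\label{cor}
Let $d=2$, and let $F$ be a linear combination of the $H_\xi$ with $|\xi|\le J-2$. For all sites $x,x'$,
\[
\Big\|\sum_y\tau_y\wick{\eta_x\eta_{x'}F}\Big\|_{-1,\lambda}+\Big\|\sum_y\tau_y\wick{\eta_xF}\Big\|\le NJ^C\|F\|.
\]
\end{cor}

\begin{proof}
A given configuration is of the form $\tau_y(\xi+\delta_x)$ for at most $J$ pairs $(y,\xi)$, and $\|H_{\xi+\delta_x}\|\le2J\|H_\xi\|$. This bounds the second term. For the first, apply Lemma \ref{lem:move} to the particle at $x'+y$ and use \eqref{eq:star1}.
\end{proof}

When we use the bound on the first term, we say that we \emph{pin} the particles $x$ and $x'$.

\section{Approximate resolvents}

The periodic dynamics has smooth coefficients and conserves the total energy. So $C_c^\infty$ is preserved by the semigroups of $L$ and $L^*=S-A$, and is a core for both. For $U\in L^2$ we understand $LU$ by duality.

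\begin{lemma}\label{lem:crit}
Let $\re z=\lambda$ and $f,U\in L^2$, and suppose that $\|(z-L)U-f\|_{-1,\lambda}\le K$. Then $\mathcal G=\langle f,(z-L)^{-1}f\rangle$ satisfies
\[
|\mathcal G-\langle f,U\rangle|\le K\sqrt{\re\mathcal G}.
\]
In particular, if $\re\langle f,U\rangle\asymp|\langle f,U\rangle|\asymp B$ and $K^2\le CB$, then $\re\mathcal G\asymp|\mathcal G|\asymp B$.
\end{lemma}

\begin{proof}
For $g\in C_c^\infty$ we have $|\langle(\bar z-L^*)g,U\rangle-\langle g,f\rangle|\le K\|g\|_{1,\lambda}$ and $\|g\|^2_{1,\lambda}=\re\langle(\bar z-L^*)g,g\rangle$. Let $g$ tend to $(\bar z-L^*)^{-1}f$ in the graph norm.
\end{proof}

We now relate the resolvent to $S(x,t)$. For $k\in(2\pi/N)\Z^d$ let
\[
\boldsymbol\eta=N^{-d/2}\sum_xe^{-\ii k\cdot x}\eta_x,\qquad \mathbf q^i=N^{-d/2}\sum_xe^{-\ii k\cdot x}q^i_x,\qquad \mathbf j=2\sum_ia_i(1-e^{-\ii k_i})\mathbf q^i,
\]
and $\omega=4\sum_i(\ii a_i\sin k_i+\cos k_i-1)$. By \eqref{eq:cont}, $L\boldsymbol\eta=\omega\boldsymbol\eta+\mathbf j$ and $L^*\boldsymbol\eta=\bar\omega\boldsymbol\eta-\mathbf j$. Also $\langle\boldsymbol\eta,\mathbf j\rangle=0$. Applying $\partial_t-\omega$ twice to $\hat S(k,t)=\sum_xe^{-\ii k\cdot x}S(x,t)=\langle\boldsymbol\eta,e^{tL}\boldsymbol\eta\rangle$, we find
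\begin{equation}\label{eq:Shat}
\hat S(k,t)=2e^{\omega t}-\int_0^t(t-s)e^{\omega(t-s)}\langle\mathbf j,e^{sL}\mathbf j\rangle\,ds .
\end{equation}
By Proposition \ref{prop} this identity passes to the limit $N\to\infty$ for every $k$. We have $\omega+\ii k\cdot v=-2|k|^2+O(|k|^3)$ and $\sigma(k,t)=2-\re e^{\ii k\cdot vt}\hat S(k,t)$. Expanding to second order in $k$ and then taking Laplace transforms gives \eqref{eq:GK}.

The function $2\sigma(k,t)$ is the limit of $\langle|e^{\ii k\cdot vt}\boldsymbol\eta(t)-\boldsymbol\eta(0)|^2\rangle$. Therefore $0\le\sigma\le4$, and by stationarity $V=\sigma(k,\cdot)$ satisfies
\begin{equation}\label{eq:sub}
\big|\sqrt{V(t+s)}-\sqrt{V(t)}\big|\le\sqrt{V(s)},\qquad s,t\ge0 .
\end{equation}
So does $V(t)=tD_{i,i}(t)=\lim_{\epsilon\to0}\sigma(\epsilon e_i,t)/2\epsilon^2$. This allows us to invert Laplace transforms; a similar argument appears in \cite{RS}.

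\begin{lemma}\label{lem:taub}
Let $V$ be continuous and satisfy \eqref{eq:sub}, and let $\bar V(t)=t^{-1}\int_0^\infty e^{-s/t}V(s)ds$.
\begin{enumerate}
\item With $C_0=4e^2$, we have $\sup_{s\le t}V(s)\le C_0\bar V(t)$.
\item If $\bar V(Kt)\ge4C_0\bar V(t)$, then $V(t)\ge C_0\bar V(t)/2K^2$.
\item If $\bar V(t)\sim\kappa t(\log t)^{2/3}$, then $V(t)\sim\kappa t(\log t)^{2/3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), average $V(s)\le2V(u)+2V(s+u)$ over $u\in[0,t]$. Next, \eqref{eq:sub} and (1) give $V(s)\le2(s/t)^2V(t)+2C_0\bar V(t)$. Hence $\bar V(Kt)\le4K^2V(t)+2C_0\bar V(t)$, which is (2).

For (3), let $V_t(s)=V(ts)/(t(\log t)^{2/3})$. By the continuity theorem for Laplace transforms, $V_t(s)ds$ converges vaguely to $\kappa s\,ds$. By \eqref{eq:sub} and (1), the limit superior of $\sup_{|s-1|\le\epsilon}|\sqrt{V_t(s)}-\sqrt{V_t(1)}|$ is at most $C\sqrt\epsilon$. Hence $V_t(1)\to\kappa$.
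\end{proof}

The last lemma of this section concerns $d=1$, with $N$ even. Call $f$ \emph{centred on block $y$} if it has zero conditional mean given the total energy in $\{2y-1,\dots,2y+2\}$ and the momenta outside this block.

\begin{lemma}\label{lem:block}
If $f_y$ is centred on block $y$ for each $y$, then $\|\sum_yf_y\|_{-1,\lambda}^2\le C\sum_y\|f_y\|^2$.
\end{lemma}

\begin{proof}
Every rotation $O$ of the four momenta of a block is a product of six rotations of neighbouring coordinates. So $\|g\circ O-g\|\le C\sum_x\|X_{x,x+1}g\|$, where the sum runs over the three bonds of the block. Averaging over Haar measure gives $|\langle g,f_y\rangle|\le C\|f_y\|\sum_x\|X_{x,x+1}g\|$. Now sum over $y$.
\end{proof}

\section{The one dimensional case}

By reflection we may assume $a>0$. The variables $\zeta_y=(E_{2y-1}+E_{2y})/2$ are independent and exponential with mean one. Put $\partial_y=\partial_{\zeta_y}-\partial_{\zeta_{y+1}}$. If $f$ is a function of $\zeta$, then $X_{2y-1,2y}f=0$ and
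\begin{equation}\label{eq:Azeta}
X_{2y,2y+1}f=p_{2y}p_{2y+1}\partial_yf,\qquad Af=a\sum_yE_{2y}E_{2y+1}\partial_yf .
\end{equation}
We compare $A$ with the generator $\K=\sum_y\K_y$ of the stick process \cite{Se}, where
\[
\K_yf=\int_0^{\zeta_{y+1}}\big[f(\dots,\zeta_y+u,\zeta_{y+1}-u,\dots)-f\big]du .
\]
The function $E_{2y}E_{2y+1}\partial_yf-\K_yf$ is centred on block $y$. Indeed, the mean of $E_{2y}E_{2y+1}$ given $\zeta$ is $\zeta_y\zeta_{y+1}$. Given $s=\zeta_y+\zeta_{y+1}$, the variable $u=\zeta_y$ is uniform on $[0,s]$, and both terms have mean $s^{-1}\int_0^su(s-u)\partial_yf\,du$.

Let $\ell=\lceil\lambda^{-2/3}\rceil$, $\delta=\ell^{-1/2}$ and $n=\ell^2$. Let $(F_y)_{y\in\Z}$ be independent exponential variables, independent of $p$, with means
\[
\theta_y=1/\nu_y=1+\delta\max(-1,\min(1,y/\ell)).
\]
We write $\E_F,\PP_F,\Cov_F$ for integration over $F$ alone, and $\E,\PP$ for integration over everything. With $s_y(z)=\mathbf 1_{y\le z}-\mathbf 1_{y\le0}$, define
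\[
Y_z=\sum_ys_y(z)(\zeta_y-F_y),\qquad M=\max_{|z|\le n}Y_z=Y_Z,\qquad \Phi=\E_FM .
\]
Thus $Y$ is a two-sided random walk with $Y_0=0$, and $Z$ is its almost surely unique maximizer in $[-n,n]$. Our approximate resolvent is a multiple of $[\Phi]$, where for $k\in(2\pi/N)\Z$ and a local function $f$,
\[
[f]=N^{-1/2}\sum_{y=1}^{N/2}e^{-2\ii ky}(\tau_{2y}f-\langle f\rangle).
\]
If $f$ depends on $r$ consecutive sites, then $\|[f]\|\le C\sqrt r\|f\|$.

Each step of $Y$ away from the origin multiplies $\E e^{\delta Y_z/2}$ by at most $1+C\delta^2$. Beyond distance $\ell$ the factor is at most $1-c\delta^2$. With the maximal inequality for supermartingales, this gives
\begin{equation}\label{eq:tail}
\E e^{\delta Y_z/2}\le Ce^{-c|z|/\ell},\qquad \PP\Big(\max_{|z|\ge j\ell}Y_z\ge0\Big)\le Ce^{-cj}.
\end{equation}

\begin{lemma}\label{lem:loc}
For $|z|\le n$, let $V(z)$ be a function of $F$ and $(\zeta_y)_{|y|\le|z|}$. Assume that $\|\max_{|z|\le j\ell}|V(z)|\,\|_{L^4}\le bj^2$ for $1\le j\le\ell$. Then $f=\E_FV(Z)$ satisfies $\|f\|\le Cb$ and $\|[f]\|\le Cb\,\ell^{1/2}$.
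\end{lemma}

\begin{proof}
Let $Z_j$ maximize $Y$ on $[-j\ell,j\ell]$. The function $f_j=\E_FV(Z_j)$ depends on at most $Cj\ell$ consecutive sites. We have $f_\ell=f$ and $\|f_1\|\le b$. By \eqref{eq:tail} and H\"older's inequality, $\|f_{j+1}-f_j\|\le Cbe^{-cj}$. Sum over $j$.
\end{proof}

Taking $V=Y$ and using Doob's inequality, we obtain
\begin{equation}\label{eq:PhiL2}
\|\Phi\|\le C\ell^{1/2},\qquad \|[\Phi]\|\le C\ell .
\end{equation}
Let $P(u)=u^2/2-2u+1$.

\begin{lemma}\label{lem:eq}
We have $\K\Phi=2(\tau_2\Phi-\Phi)-P(\zeta_1)+r$, with $\|[r]\|\le C\ell^{-1/2}$.
\end{lemma}

\begin{proof}
Call \emph{remainder} a function of at most $Cn$ consecutive sites with norm at most $C\ell^{-3/2}$. A remainder satisfies the bound required of $r$.

Let $\K'_yf=\int_0^{F_y}[f(\dots,F_y-u,F_{y+1}+u,\dots)-f]du$. For $y\ne0$, the moves in $\K_y$ and $\K'_y$ both raise $Y_y$ by $u$ and leave the other $Y_z$ unchanged. For $y=0$ they lower all the other $Y_z$ by $u$. Note that $Y_y+F_y=Y_{y-1}+\zeta_y$. So for $|y|\le n$, with $Q_y=\frac12((Y_y+\zeta_{y+1}-M)^+)^2$,
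\begin{equation}\label{eq:dual}
\K_yM=Q_y-\mathbf 1_{y=0}\,\zeta_1^2/2,\qquad \K'_yM=Q_{y-1}-\mathbf 1_{y=0}\,F_0^2/2 .
\end{equation}
For $|y|>n$ both left-hand sides vanish. By \eqref{eq:tail} and $M\ge0$, $\E_FQ_n$ and $\E_FQ_{-n-1}$ are remainders.

Put $\varepsilon_y=\nu_{y-1}-\nu_y$. It lies in $[0,C\ell^{-3/2}]$ and vanishes outside $I=(-\ell,\ell]$. Let $\kappa_y(t)=\int_0^t(e^{-\varepsilon_yu}-1)du$. A change of variables gives
\[
\E_F\K'_yM=\Cov_F\big(M,\,F_{y+1}-F_y+\kappa_{y+1}(F_{y+1})\big).
\]
The linear terms telescope to zero, because $M$ depends on neither $F_{n+1}$ nor $F_{-n}$. Summing \eqref{eq:dual} over $y$, we get
\begin{equation}\label{eq:KPhi}
\K\Phi=1-\zeta_1^2/2+\sum_{y\in I}\Cov_F(M,\kappa_y(F_y))+\text{remainder}.
\end{equation}

In $\tau_2\Phi$ the walk has steps $\zeta_{y+1}-F_y$. By \eqref{eq:tail}, replacing the window $[-n,n]$ by $[-n-1,n-1]$ produces a remainder. After a shift of the index, we have a walk with steps $\zeta_y-F_{y-1}$ on $[-n,n]$, whose value at the origin is $F_0-\zeta_1$. The law of $(F_{y-1})_y$ has density $\Lambda=\prod_{y\in I}\Lambda_y(F_y)$ with respect to that of $F$, where $\Lambda_y(t)=(\nu_{y-1}/\nu_y)e^{-\varepsilon_yt}$. Hence
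\begin{equation}\label{eq:shift}
\tau_2\Phi-\Phi=1-\zeta_1+\Cov_F(M,\Lambda)+\text{remainder}.
\end{equation}
The variances of the $\Lambda_y$ add up to at most $C\ell^{-2}$, so $\Lambda-1-\sum_y(\Lambda_y-1)$ has $L^2$ norm at most $C\ell^{-2}$. Since $M$ is $1$-Lipschitz in each $F_y$, its conditional mean given $\zeta$ and $(F_y)_{y\in I}$ has $F$-variance at most $C\ell$. We may therefore replace $\Lambda$ by $\sum_y\Lambda_y$ in \eqref{eq:shift}, at the cost of a remainder. With \eqref{eq:KPhi}, this gives
\[
r=\sum_{y\in I}\Cov_F(M,\psi_y(F_y))+\text{remainder},\qquad \psi_y=\kappa_y-2\Lambda_y .
\]

We have $\psi_y'(t)=\varepsilon_y(2-t)+O(\varepsilon_y^2(1+t^2))$. Let $\tilde\psi_y(t)=\int_0^\infty[\psi_y(t+u)-\E\psi_y(F_y)]e^{-\nu_yu}du$. Since $\partial M/\partial F_y=-s_y(Z)$, integration by parts shows that the last sum equals $-\E_FV(Z)$, where
\[
V(z)=\sum_{y\in I}s_y(z)\tilde\psi_y(F_y).
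\]
The variables $\tilde\psi_y(F_y)$ are independent and $O(\ell^{-3/2})$ in $L^4$. Their means are
\[
\theta_y\E[F_y\psi_y'(F_y)]=2\varepsilon_y\theta_y^2(1-\theta_y)+O(\varepsilon_y^2)=O(\ell^{-2}).
\]
So $\max_z|V(z)|$ is $O(1/\ell)$ in $L^4$, and Lemma \ref{lem:loc} completes the proof.
\end{proof}

The square of the gradient of $\Phi$ involves two copies of $F$, and this leads to a walk in a wedge. We use the following consequence of \cite[Theorem 1]{DW}. Consider a planar random walk with centred steps, identity covariance and moments of all orders, started at a point $x$ of an open wedge of angle $\alpha<\pi$. Then the probability that it stays in the wedge for $\ell$ steps is at most $C(x)\ell^{-\pi/(2\alpha)}$.

\begin{lemma}\label{lem:wedge}
Let $\epsilon=\pm1$, and let $\alpha_r,\beta^1_r,\beta^2_r$, $r\ge1$, be independent exponential variables with means in $[1-3\delta,1+3\delta]$. Put $\Sigma^i_j=\epsilon\sum_{r\le j}(\alpha_r-\beta_r^i)$. Then for $b\ge0$,
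\[
\PP(\Sigma^i_j\ge-b\ \text{ for all } j\le\ell,\ i=1,2)\le C(1+b)^C\ell^{-3/4}.
\]
\end{lemma}

\begin{proof}
By monotonicity and scaling, we may assume that the $\beta^i_r$ have mean $1$ and the $\alpha_r$ have mean $1+\epsilon s$, with $0\le s\le7\delta$. Let $\mathcal S_j$ be the event that both walks are nonnegative up to time $j$, and let $\pi_s(j)$ be its probability.

The event $\{\Sigma^i_r\ge\sqrt j\text{ for }j\le r\le2j,\ i=1,2\}$ has probability at least $c$, uniformly in $j$ and $s$. This follows from Donsker's theorem at $s=0$ and monotonicity in $s$. Both events are increasing in the variables $\epsilon\alpha_r$ and $-\epsilon\beta^i_r$, so Harris' inequality gives $\pi_s(2j)\ge c\pi_s(j)$. Hence, for some $\kappa\ge1$,
\begin{equation}\label{eq:doubling}
\pi_s(j')\ge c(j/j')^\kappa\pi_s(j)\quad(j\le j'),\qquad \pi_s(j)\ge cj^{-\kappa}.
\end{equation}
In the same way, for $j=\lceil b^2\rceil+1$, the event $\mathcal S_j\cap\{\Sigma_j^1,\Sigma^2_j\ge b\}$ has probability at least $cj^{-\kappa}$. By the Markov property at time $j$, the probability in the lemma is at most $Cj^\kappa\pi_s(\ell)$.

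To remove the drift, write
\[
\frac d{ds}\log\pi_s(\ell)=\frac{\epsilon}{(1+\epsilon s)^2}\,\E\Big[\sum_{r\le\ell}(\alpha_r-1-\epsilon s)\,\Big|\,\mathcal S_\ell\Big].
\]
For dyadic $j<\ell$, the part of the sum with $j<r\le2j$ is independent of $\mathcal S_j$. By H\"older's inequality with exponent $4\kappa$ and \eqref{eq:doubling}, its conditional mean is at most $C\sqrt j\,(\ell/j)^{1/4}$ in absolute value. The term $r=1$ contributes at most $C\ell^{1/4}$. So the derivative is $O(\ell^{1/2})$, and $\pi_s(\ell)\le C\pi_0(\ell)$.

At $s=0$ the two walks are centred and have correlation $1/2$. The linear map that normalizes their covariance sends the quadrant to a wedge of angle $2\pi/3$. Starting the pair from $(1,1)$, we get $\pi_0(\ell)\le C\ell^{-3/4}$ from \cite{DW}.
\end{proof}

\begin{lemma}\label{lem:grad}
Let $\rho_y=(1+\zeta_y+\zeta_{y+1})^2\,\PP_F(Y_y+\zeta_{y+1}\ge M)$. For $|y|\le n$ we have $\|\rho_y\|\le C\ell^{-3/4}e^{-c|y|/\ell}$.
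\end{lemma}

\begin{proof}
Write $\|\rho_y\|^2$ using two independent copies $F^1,F^2$ of $F$ and the corresponding walks $Y^1,Y^2$. Let $b=\zeta_y+\zeta_{y+1}+F^1_{y+1}+F^2_{y+1}$. If the event in $\rho_y$ occurs for both copies, then for $i=1,2$,
\begin{equation}\label{eq:two}
Y^i_{y-1}-Y^i_z\ge-b\quad(-n\le z<y),\qquad Y^i_{y+1}-Y^i_z\ge-b\quad(y<z\le n).
\end{equation}
The steps in the first condition, the steps in the second, and $b$ are independent.

Let $y'$ be the neighbour of $y$ closer to the origin, with $y'=0$ if $y=0$. Taking $z=0$ in \eqref{eq:two}, we see that we may insert the factor $e^{\delta(Y^1_{y'}+b)/2}$, which is at least one. By \eqref{eq:tail}, the weight $e^{\delta Y^1_{y'}/2}$ has mass at most $Ce^{-c|y|/\ell}$. After normalization it leaves all the variables independent and exponential, with means in $[1-3\delta,1+3\delta]$, and it does not affect $b$.

If $|y|<n-\ell$, Lemma \ref{lem:wedge} applies to each of the two conditions in \eqref{eq:two}. This gives
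\[
\|\rho_y\|^2\le Ce^{-c|y|/\ell}\,\ell^{-3/2}\,\E[(1+b)^Ce^{\delta b/2}].
\]
If $|y|\ge n-\ell$, the factor $e^{-c|y|/\ell}$ suffices by itself, after decreasing $c$.
\end{proof}

\begin{lemma}\label{lem:over}
Let $\gamma_y=\langle P(\zeta_y)\Phi\rangle$ and $\Pi=\sum_ye^{2\ii k(y-1)}\gamma_y$. There is $c_0>0$ such that $\re\Pi\asymp|\Pi|\asymp\ell^{1/2}$ for $|k|\le c_0/\ell$.
\end{lemma}

\begin{proof}
Integration by parts gives $\gamma_y=\frac12\E[\zeta_y(\zeta_y-2)s_y(Z)]$. Apply Lemma \ref{lem:loc} to the centred walks $V(z)=\sum_yc_ys_y(z)\zeta_y(\zeta_y-2)$, with $c_y=1$ and with $c_y=|y-1|$. This yields $\sum_y\gamma_y\le C\ell^{1/2}$ and $\sum_y|y-1|\gamma_y\le C\ell^{3/2}$. It remains to show that $\gamma_y\ge0$ and $\sum_y\gamma_y\ge c\ell^{1/2}$.

For $-n<y\le n$ we have $\{Z\ge y\}=\{\zeta_y>B\}$, where $B$ is the sum of $F_y$ and a variable independent of $(\zeta_y,F_y)$. Integrating over $\zeta_y$,
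\[
\gamma_y=\tfrac12\E[B^2e^{-B};B>0],\qquad \gamma'_y:=\E[(\zeta_y-1)s_y(Z)]=\E[Be^{-B};B>0].
\]
The density of $B$ is $e^{-\nu_yu}$ times a nondecreasing function of $u$. By Chebyshev's association inequality for the measure $ue^{-(1+\nu_y)u}du$, we get $\gamma_y\ge\gamma'_y/(1+\nu_y)\ge\gamma'_y/3\ge0$.

Split $Y=Y'+Y''$, with $Y'_z=\sum_ys_y(z)(\zeta_y-1)$. Then $\sum_y\gamma'_y=\E Y'_Z$. Let $z_0$ maximize $Y''$ on $[-n,n]$, and let $z_1\in\{-\ell,\ell\}$ be at distance at least $\ell$ from $z_0$. Both are functions of $F$. We have
\[
Y'_Z\ge M-Y''_{z_0}\ge Y'_{z_0}+(Y_{z_1}-Y_{z_0})^+,\qquad \E Y'_{z_0}=0 .
\]
Since $\E Y''_{z_0}\le\E M$, \eqref{eq:PhiL2} shows that the nonnegative variable $Y''_{z_0}-Y''_{z_1}$ has mean at most $C\ell^{1/2}$. So it is at most $2C\ell^{1/2}$ with probability at least $1/2$. Given $F$, the central limit theorem shows that $Y'_{z_1}-Y'_{z_0}$ exceeds $(2C+1)\ell^{1/2}$ with probability at least $c$. Hence $\E Y'_Z\ge c\ell^{1/2}$.
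\end{proof}

\begin{proof}[Proof of Theorem \ref{th:1}]
Let $|k|\le c_0/\ell$ and $f_y=E_{2y}E_{2y+1}\partial_y\Phi-\K_y\Phi$. For $|y|\le n$ we have $\partial_y\Phi=\PP_F(Z=y)-\mathbf 1_{y=0}$, and $Q_y\le\zeta_{y+1}^2\mathbf 1_{Y_y+\zeta_{y+1}\ge M}$. By \eqref{eq:Azeta}, \eqref{eq:dual} and Lemma \ref{lem:grad},
\[
\sum_y\big(\|f_y\|+\|X_{2y,2y+1}\Phi\|\big)\le C+C\sum_{|y|\le n}\|\rho_y\|\le C\ell^{1/4}.
\]
We use the triangle inequality on each bond and on each block, together with \eqref{eq:PhiL2} and Lemma \ref{lem:block}. Since $\lambda\asymp\ell^{-3/2}$, we obtain
\begin{equation}\label{eq:norms}
\|[\Phi]\|_{1,\lambda}+\big\|[\textstyle\sum_yf_y]\big\|_{-1,\lambda}\le C\ell^{1/4}.
\end{equation}
Given $s=\zeta_y+\zeta_{y+1}$, the three functions $q^1_{2y}$, $q^1_{2y+1}$ and $P(\zeta_{y+1})$ all have mean $s^2/6-s+1$. So Lemma \ref{lem:block} also gives
\begin{equation}\label{eq:qP}
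\big\|\mathbf q^1-(1+e^{-\ii k})[P(\zeta_1)]\big\|_{-1,\lambda}\le C .
\end{equation}

Set $U=a^{-1}(1+e^{-\ii k})[\Phi]$ and $z=\lambda+4\ii ak$. Since $A\Phi=a\K\Phi+a\sum_yf_y$, Lemma \ref{lem:eq} yields
\[
(z-L)U=\big(z-2a(e^{2\ii k}-1)\big)U-SU+(1+e^{-\ii k})\big([P(\zeta_1)]-[r]-[\textstyle\sum_yf_y]\big).
\]
The first coefficient is $\lambda+O(k^2)=O(\lambda)$, so the first two terms have $H_{-1}$ norm at most $C\|U\|_{1,\lambda}$. Also $\|[r]\|_{-1,\lambda}\le\lambda^{-1/2}\|[r]\|\le C\ell^{1/4}$. By \eqref{eq:norms} and \eqref{eq:qP},
\[
\|(z-L)U-\mathbf q^1\|_{-1,\lambda}\le C\ell^{1/4},\qquad
\langle\mathbf q^1,U\rangle=\frac{|1+e^{-\ii k}|^2}{2a}\,\Pi+O(\ell^{1/4}).
\]
Lemmas \ref{lem:crit} and \ref{lem:over} show that $\mathcal G=\langle\mathbf q^1,(z-L)^{-1}\mathbf q^1\rangle$ satisfies $\re\mathcal G\asymp|\mathcal G|\asymp\lambda^{-1/3}$.

For $k=0$ this gives $R_1(\lambda)\asymp\lambda^{-1/3}$. Then $D_{1,1}(t)\asymp t^{1/3}$ follows from \eqref{eq:GK} and Lemma \ref{lem:taub}.

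For general $k$, the Laplace transform of \eqref{eq:Shat} is
\[
\int_0^\infty e^{-zt}\hat S(k,t)\,dt=\frac2{z-\omega}-\frac{4a^2|1-e^{-\ii k}|^2\,\mathcal G}{(z-\omega)^2},\qquad z-\omega=\lambda+O(k^2).
\]
Take $\lambda=1/t$ and let $N\to\infty$. For $|k|\le ct^{-2/3}$, the function $V=\sigma(k,\cdot)$ then satisfies $\bar V(t)\asymp k^2t^{4/3}$. The bounds on $\sigma$ follow from Lemma \ref{lem:taub}, with $K$ a large constant, and from $\sigma\le4$. Finally, since $\sigma\ge0$, they give
\[
\sum_x|x-vt|\,S(x,t)=\frac1\pi\int_\R\frac{\sigma(k,t)}{k^2}\,dk\asymp t^{2/3}.\qedhere
\]
\end{proof}

\section{The $2$-dimensional case}

Let $m=\lceil(\log|\log\lambda|)^2\rceil$ and $\ell_j=2^{j+m}$, and let $J$ be the largest integer with $2^m\ell_J\le\lambda^{-1/2}$. Thus $J\log2=|\log\lambda|/2+O(m)$. A number is \emph{negligible} if it is $O(J^C2^{-m})$; such a number tends to zero faster than any power of $J$. For functions we write $f\simeq f'$ if $N^{-1}\|f-f'\|_{-1,\lambda}$ is negligible.

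Let $x_\parallel,x_\perp$ be the coordinates along and across $a$, and let $\partial_a=a\cdot\nabla=|a|\partial_\parallel$. On $\R^2$, the symbol $\Delta$ denotes the continuous Laplacian. The effective longitudinal diffusivity at scale $\ell_j$ will be $2u_j$, where
\[
u_j=\Big(1+\frac{3|a|^2\log2}{2\pi}\,j\Big)^{2/3}.
\]
Fix a smooth nonincreasing function $\psi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $\chi(r)=\psi(r/2)-\psi(r)$. Define
\[
G_j(x)=\frac1{8\pi\sqrt{u_j}}\int_{|x|_j/\ell_j}^\infty\chi(r)\frac{dr}r,\qquad |x|_j^2=\frac{x_\parallel^2}{u_j}+x_\perp^2,\qquad b_j=-4\partial_aG_j .
\]
The function $G_j$ is even, and it equals $G_j(0)=\log2/(8\pi\sqrt{u_j})$ for $|x|\le\ell_j$. Its gradient is supported in $\{\ell_j\le|x|_j\le4\ell_j\}\subset\{\ell_j\le|x|\le J\ell_j\}$. For $s\le4$,
\begin{equation}\label{eq:Gbounds}
|\nabla^sG_j|\le C\ell_j^{-s},\qquad \sum_x|\nabla G_j(x)|^2\le C(1+j)^{-1/3},\qquad \sum_xb_j(x)^2\le C(1+j)^{-1}.
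\end{equation}
Let $K_{u,\ell}$ be the image of the probability density $-\psi'(|x|)/(2\pi|x|)$ under the dilation by $\sqrt u\,\ell$ along $a$ and by $\ell$ across $a$. A computation in polar coordinates gives
\begin{equation}\label{eq:Poisson}
-4(u_j\partial_\parallel^2+\partial_\perp^2)G_j=K_{u_j,\ell_j}-K_{u_j,\ell_{j+1}} .
\end{equation}
Since $du_j/dj=8|a|^2G_j(0)$, we have
\begin{equation}\label{eq:flow}
1+8|a|^2\sum_{i<j}G_i(0)=u_j+O(1).
\end{equation}

For $y\in\R^2$ and $0\le j<J$, let $\beta_j(y)=\sum_zb_j(y-z)\eta_z$. Define
\[
\phi_{j,l}(y)=\sum\beta_{j_1}(y)\cdots\beta_{j_s}(y),\qquad \phi_j=\phi_{j,J-1},
\]
where the sum runs over $s\ge0$ and over chains $j\le j_1<\dots<j_s\le l$ whose gaps are at least $m$. The empty chain contributes $1$. The factors of a product involve disjoint sets of sites, so they are independent. Sorting the chains by their first element gives
\begin{equation}\label{eq:rec}
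\phi_j=1+\sum_{j\le l<J}\beta_l\,\phi_{l+m}.
\end{equation}
With $\bar x=(x+x')/2$, our approximate resolvent is
\[
U=\sum_{j<J}\sum_{x,x'}G_j(x-x')\,\phi_{j+m}(\bar x)\,\wick{\eta_x\eta_{x'}} .
\]
Its degree is at most $J/m+3$. In each monomial the pair $\{x,x'\}$ has diameter at most $J\ell_j$. All other particles are at distance at least $\ell_{j+m}/2$ from the pair and from one another. In particular, the pair can be recovered from the monomial as its closest pair.

\begin{lemma}\label{lem:phi}
For $0\le j\le2J$ and $1\le s\le3$, uniformly in $y$ and $l$,
\[
\|\phi_{j,l}(y)\|^2\le C\Big(\frac J{1+j}\Big)^{1/3},\qquad \|\nabla^s\phi_j(y)\|\le J^C\ell_j^{-s}.
\]
\end{lemma}

\begin{proof}
Let $B=\sum_{j\le i<J}|b_i|$. The coefficient of $\eta_{z_1}\cdots\eta_{z_r}$ in $\phi_{j,l}(y)$ is bounded by $\prod_iB(y-z_i)$, and $\|\eta_z\|^2=2$. Hence $\|\phi_{j,l}(y)\|^2\le\exp(2\sum_zB(y-z)^2)$. The sum differs from $\int B^2$ by a negligible amount.

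We have $b_ib_{i'}=0$ if $|i-i'|\ge2$. Writing $(x_\parallel/\sqrt{u_i},x_\perp)=(r\cos\vartheta,r\sin\vartheta)$, we find $|b_i|=|a|\,|\cos\vartheta|\,\chi(r/\ell_i)/(2\pi u_ir)$. Replacing $u_{i+1}$ by $u_i$ in $b_{i+1}$ makes a relative error $O(1/(1+i))$ in $L^2$. Since $\chi(2r)+\chi(r)+\chi(r/2)=1$ on the support of $\chi$, and $\int\chi(r)dr/r=\log2$,
\[
\int(b_i^2+2|b_ib_{i+1}|)=\frac{|a|^2\log2}{4\pi u_i^{3/2}}+O((1+i)^{-2})=\frac1{6(1+i)}+O((1+i)^{-2}).
\]
Summing over $i$ proves the first bound.

By the Leibniz rule, $\nabla^s\phi_j$ is a sum of at most $CJ^s$ products of independent factors. Each factor is either some $\phi_{i,l}$, of which there are at most $s+1$, or a derivative $\nabla^r\beta_i$ with $i\ge j$. The latter has norm at most $J^C\ell_i^{-r}$, and the orders $r$ add up to $s$.
\end{proof}

Set
\[
\Gamma_j=\sum_{0\le i\le j-m}G_i(0),\qquad \Theta_j=-(4\Delta+32\Gamma_j\partial_a^2)G_j,\qquad W(x)=-4\sum_{j<J}\sum_{x'}\partial_2G_j(x-x')\eta_{x'}\phi_{j+m}(x).
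\]

\begin{lemma}\label{lem:LU}
We have
\[
LU\simeq\sum_xq^1_x(\phi_0(x)-1)-\sum_{j<J}\sum_{x,x'}\Theta_j(x-x')\eta_x\eta_{x'}\phi_{j+m}(x)+a_2\sum_x(q_x^2-q^1_x)W(x).
\]
\end{lemma}

\begin{proof}
Because of the separation, $L$ acts separately on the pair and on each of the other particles. For the pair we use \eqref{eq:L2} with $F(x,x')=G_j(x-x')\phi_{j+m}(\bar x)$. Sums over levels cost only powers of $J$, so we estimate the errors at fixed levels, using Corollary \ref{cor} and Lemma \ref{lem:phi}.

\emph{Action on $\phi_{j+m}$.} By the Leibniz rule,
\[
(L-4\partial_a)\phi_{j+m}=\sum_{l\ge j+m}\phi_{j+m,l-m}\,\big((L-4\partial_a)\beta_l\big)\,\phi_{l+m}.
\]
By \eqref{eq:L1}, $(L-4\partial_a)\beta_l(y)$ is a combination of the $\eta_z$, with coefficients $O(\ell_l^{-3})$, and of the $q^i_z$, with coefficients $O(\ell_l^{-2})$. Here $z$ is within distance one of the support of $b_l(y-\cdot)$.

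For the $\eta_z$ we pin $x,x'$ and sum over the $J^C\ell_j^2$ values of $x-x'$. This gives $J^C\ell_j^2/\ell_l^2$. For the $q^i_z$ we pin the two particles of $q_z^i$. The remaining sum over $J^C\ell_j^2\ell_l^2$ unordered pairs $\{x,x'\}$ has orthogonal terms, and this gives $J^C\ell_j/\ell_l$. Both bounds are negligible. So the action on $\phi_{j+m}$ contributes $4\sum_{x,x'}G_j(x-x')\partial_a\phi_{j+m}(\bar x)\wick{\eta_x\eta_{x'}}$.

\emph{First term of \eqref{eq:L2}.} By Taylor's formula,
\[
(\mathcal T_x+\mathcal T_{x'})F=4\Delta G_j(x-x')\,\phi_{j+m}(x)-4G_j(x-x')\,\partial_a\phi_{j+m}(\bar x),
\]
up to an error of norm $J^C(\ell_j^{-3}+\ell_j^{-1}\ell_{j+m}^{-1})$. Pinning $x,x'$ and summing over $x-x'$ shows that the error is negligible. The term in $\partial_a\phi_{j+m}$ cancels the previous contribution.

\emph{Second term.} We have $F(x+e_i,x')-F(x,x')=\partial_iG_j(x-x')\phi_{j+m}(x)$, up to an error of norm $J^C(\ell_j^{-2}+\ell_{j+m}^{-1})$. Pin the particles of $q^i_x$. The errors for different $x'$ are orthogonal, so their sum has norm $J^C(\ell_j^{-1}+2^{-m})$, which is negligible. After summation over $j$, and by \eqref{eq:rec}, the main part gives the first and last sums of the statement.

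\emph{Third term.} It equals
\[
-8G_j(0)\sum_{i,x}a_i\eta_x\big[\phi_{j+m}(x+e_i/2)-\phi_{j+m}(x-e_i/2)\big].
\]
Expand $\phi_{j+m}$ by \eqref{eq:rec}. At level $l$, the coefficient of $\eta_x\eta_z$ is $-8G_j(0)\,\partial_ab_l(x-z)\phi_{l+m}(x)$, up to an error of norm $J^C(\ell_l^{-3}+\ell_l^{-1}\ell_{l+m}^{-1})$. Pinning $x,z$ shows that the error is negligible. Summing over $j\le l-m$ gives $32\Gamma_l\partial_a^2G_l(x-z)\phi_{l+m}(x)$. Together with $4\Delta G_l$, this is the term in $\Theta_l$.

\emph{Fourth term.} Since $G_j$ is constant near the origin, the coefficient of $q_x^i$ has norm at most $J^C\ell_{j+m}^{-1}$. It is negligible by pinning.
\end{proof}

On $\Z^2$ define $c_j=\delta_{e_1}-\sum_{0\le i<j}\Theta_i$ and $K_j=K_{u_j,\ell_j}$.

\begin{lemma}\label{lem:c}
For $0\le j\le J$ we have $\|c_j\|_{\ell^1}\le J^C$ and $|c_j-K_j|_*\le m^C$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:Gbounds}. By \eqref{eq:Poisson} and \eqref{eq:flow}, there are numbers $\varepsilon_i=O(m)$ such that
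\[
c_j-K_j=(\delta_{e_1}-K_0)+\sum_{i<j}(K_{u_i,\ell_{i+1}}-K_{i+1})-\sum_{i<j}\varepsilon_i\partial_\parallel^2G_i .
\]
The lattice sum of each $K$ here differs from $1$ by a negligible amount. By \eqref{eq:star2}, the first term has norm at most $C\sqrt m$.

The $i$th term of the first sum is supported in a ball of radius $J\ell_i$. Its $\ell^1$ norm is at most $C/(1+i)$ and its supremum is at most $C\ell_i^{-2}/(1+i)$. By \eqref{eq:star2}, its norm is at most $C\sqrt{\log J}/(1+i)$.

The second sum is the lattice divergence of the field $\sum_i\varepsilon_i\partial_\parallel G_i\,a/|a|$, up to an error which is negligible in $\ell^1$. The supports of the terms overlap at most twice, so by \eqref{eq:Gbounds} this field has squared $\ell^2$ norm at most $Cm^2\log J$. We conclude by \eqref{eq:star1}, since $\log J\le m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:2}]
Let $q=\sum_xq^1_x$. Insert \eqref{eq:rec} in the first two sums of Lemma \ref{lem:LU}. With $l'=\max(l-m+1,0)$, we obtain $LU+q\simeq I_1+I_2+a_2I_3$, where
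\begin{gather*}
I_1=\sum_{x,x'}c_J(x'-x)\eta_x\eta_{x'},\qquad I_3=\sum_x\eta_x(\eta_{x+e_2}-\eta_{x+e_1})W(x),\\
I_2=\sum_{l<J}\sum_{x,x',z}b_l(x-z)\,c_{l'}(x'-x)\,\phi_{l+m}(x)\,\eta_x\eta_z\eta_{x'} .
\end{gather*}
In every monomial the particles are at distinct sites.

We have $\lambda\ell_J^2\asymp4^{-m}$, so the second bound in \eqref{eq:star2} gives $|K_J|_*^2\le Cm$. By Lemmas \ref{lem:move} and \ref{lem:c}, $N^{-2}\|I_1\|^2_{-1,\lambda}\le m^C$.

In $I_2$ we may replace $\phi_{l+m}(x)$ by $\phi_{l+m}(\frac{x+z}2)$. Indeed, pinning $x,x'$ and using orthogonality in $z$, we bound the error by $J^C\|c_{l'}\|_{\ell^1}\ell_l/\ell_{l+m}$. Since $b_l$ is odd, exchanging $x$ and $z$ gives
\[
I_2\simeq\frac12\sum_{l<J}\sum_{x,z}b_l(x-z)\,\phi_{l+m}\big(\tfrac{x+z}2\big)\,\eta_x\eta_z\sum_{x'}\big[c_{l'}(x'-x)-c_{l'}(x'-z)\big]\eta_{x'} .
\]
We have $|x-z|\le J\ell_l\le J2^m\ell_{l'}$. By Lemma \ref{lem:c} and \eqref{eq:star2}, the bracket has $|\cdot|_*$ norm at most $m^C$ as a function of $x'$. Apply Lemma \ref{lem:move} to the particle $x'$. The configuration of the other particles determines $\{x,z\}$ as its closest pair, and then leaves at most two values of $l$. By \eqref{eq:Gbounds} and Lemma \ref{lem:phi},
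\[
N^{-2}\|I_2\|^2_{-1,\lambda}\le m^C\sum_{l<J}\frac1{1+l}\Big(\frac J{1+l}\Big)^{1/3}\le m^CJ^{1/3}.
\]

In $I_3$ we apply Lemma \ref{lem:move} to the particle at $x+e_1$ or $x+e_2$, using $|\delta_{e_2}-\delta_{e_1}|_*\le C$. The other particles determine $x$ up to two choices, and the level in $W$ up to two choices. Hence
\[
N^{-2}\|I_3\|^2_{-1,\lambda}\le C\sum_{j<J}(1+j)^{-1/3}\Big(\frac J{1+j}\Big)^{1/3}\le CJ^{2/3}.
\]

By Corollary \ref{cor} and orthogonality in $x'$, $\|U\|\le NJ^C\ell_J$. So $N^{-1}\|\lambda U\|_{-1,\lambda}\le J^C\lambda^{1/2}\ell_J$ is negligible. Altogether,
\[
N^{-2}\|(\lambda-L)U-q\|^2_{-1,\lambda}\le m^CJ^{1/3}+Ca_2^2J^{2/3}.
\]
Only the part of $U$ of degree two pairs with $q$. By \eqref{eq:flow},
\[
N^{-2}\langle q,U\rangle=8\sum_{j<J}G_j(0)=\frac{u_J}{|a|^2}+O(1),\qquad u_J=\Big(\frac{3|a|^2}{4\pi}|\log\lambda|\Big)^{2/3}+O(1).
\]

Now $R_1(\lambda)$ is the limit of $4a_1^2N^{-2}\langle q,(\lambda-L)^{-1}q\rangle$. Lemma \ref{lem:crit}, applied to $q/N$ and $U/N$, gives $R_1(\lambda)\asymp J^{2/3}$. When $a_2=0$ it gives $R_1(\lambda)=4u_J+O(m^CJ^{1/2})$. The statements on $D_{1,1}(t)$ follow from \eqref{eq:GK} and Lemma \ref{lem:taub}.
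\end{proof}

\section{Conclusions and final remarks}

Theorems \ref{th:1} and \ref{th:2} give AEM the orders of growth predicted in \cite{BKS} for $d=1$ and $d=2$. The case $d\ge3$ was treated in \cite{B}. After identifying the curvature of the current, the compressibility and the transverse diffusivity, the prefactor in Theorem \ref{th:2} agrees with those found for the Burgers equation \cite{CMT} and for ASEP \cite{M}.

Two prefactors remain undetermined. For $d=1$, the error in the resolvent equation is of the same order as the main term. So the method gives neither the constant in $D(t)$ nor the KPZ scaling function. For $d=2$ and $a_1a_2\ne0$, the same is true of the term $I_3$. It comes from the transverse current, which is proportional to $q^2_0-q^1_0$. We expect the formula for the prefactor to involve a renormalized transverse diffusivity in that case.

\section{Appendix}

\begin{proof}[Proof of Proposition \ref{prop}]
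With one Brownian motion per bond, the equations are
\[
dp_x=\sum_i\big[a_ip_x(p_{x+e_i}^2-p_{x-e_i}^2)-2p_x\big]dt+\sqrt2\sum_i\big(p_{x+e_i}dB_{x,x+e_i}-p_{x-e_i}dB_{x-e_i,x}\big).
\]
On a torus they conserve the energy, so they have global solutions, and $\mu_T$ is invariant. Fix $t$. By stationarity and the Burkholder inequality, all moments of $\sup_{s\le t}|p_x(s)|$ are bounded uniformly in $x$ and $N$.

Consider two periodic systems $p,p'$ with the same initial data and noises in the box $\{|x|_\infty\le n\}$. Let $\tau$ be the first time at which a momentum of either system in this box exceeds $n^{1/4}$ in absolute value. Then $\PP(\tau<t)$ decays faster than any power of $n$. Before time $\tau$, the drift in the box has Lipschitz constant at most $Cn^{1/2}$, and the noise is linear. Put $u_r(s)=\max_{|x|_\infty\le r}\E|p_x-p'_x|^2(s\wedge\tau)$. It\^o's formula gives
\[
u_r(s)\le Cn^{1/2}\int_0^su_{r+1}(s')\,ds',\qquad r<n .
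\]
Iterating $r=\lfloor n/2\rfloor$ times, we get $u_r(t)\le C(Ctn^{1/2})^r/r!$. By interpolation with the moment bounds, $p_x(s)-p'_x(s)$ decays faster than any power of $n$ in every $L^q$, uniformly for $|x|_\infty\le n/2-1$ and $s\le t$.

So the periodic solutions, driven by common data, form a Cauchy sequence. The limit is stationary and solves the equations. The same estimate approximates $\tau_xf(p(t))$ by a function of the data in a box of radius $|x|_\infty/2$ around $x$. For large $|x|$ this function is independent of $g(p(0))$, which gives the decay of covariances.
\end{proof}

\begin{proof}[Derivation of \eqref{eq:L2}]
On even functions of one momentum, define
\[
K^+h_{2n}=h_{2n+2},\qquad K^-h_{2n}=2n(2n-1)h_{2n-2},\qquad \mathcal Nh_{2n}=nh_{2n}.
\]
The Hermite recursions give $p^2=K^++4\mathcal N+1+K^-$, $p\partial_p=2\mathcal N+K^-$ and $\partial_p^2=K^-$. Substituting, we find
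\begin{align*}
X_{x,y}^2&=K_y^+K_x^-+K_x^+K_y^--2\mathcal N_x-2\mathcal N_y-8\mathcal N_x\mathcal N_y,\\
p_xp_yX_{x,y}&=2(K_y^+\mathcal N_x-K_x^+\mathcal N_y)+(K_y^+K_x^--K_x^+K_y^-)+2(\mathcal N_yK_x^--\mathcal N_xK_y^-)\\
&\quad+(2\mathcal N_x+K_x^-)-(2\mathcal N_y+K^-_y).
\end{align*}
The last line disappears when we sum over bonds. On configurations with two particles, the first and third brackets of $p_xp_yX_{x,y}$ give the second and third terms of \eqref{eq:L2}.

The remaining operators preserve the degree. They act on each particle as $\mathcal T$ does, with two exceptions. We have $K^-h_4=12h_2$, whereas two independent particles would give $4h_2$, and there is the additional term $-8\mathcal N_x\mathcal N_y$. These two corrections form the last term of \eqref{eq:L2}.
\end{proof}

\end{document}
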